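\documentclass[twoside,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Remark}[Proposition]{Remark}

\def\f{\mathbf{f}}
\def\g{\mathfrak{g}}
\def\k{\mathbb{K}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\A{\mathscr{A}}
\def\T{\mathscr{T}}
\def\KP{\operatorname{KP}}
\def\wt{\operatorname{wt}}
\def\im{\operatorname{im}}
\def\eps{\varepsilon}

\begin{document}

\title[Generic decomposition numbers]{Generic decomposition numbers for
Khovanov-Lauda-Rouquier algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The irreducible characters of a finite type Khovanov-Lauda-Rouquier
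algebra can depend on the ground field, and in non-simply-laced types
they can differ from the dual canonical basis even in characteristic
zero. We prove that, away from some explicit hyperplanes, the graded
decomposition numbers are nevertheless given by Lusztig's canonical
basis, in every type and every characteristic. We also prove that
every irreducible character is a non-negative combination of quantum
theta functions. Both theorems hold for the quantum unipotent
subgroups of any symmetrizable Kac-Moody algebra. The hyperplanes
cannot be avoided by taking the characteristic large compared to the
rank: already in type A$_5$ every prime is bad.
\end{abstract}

\maketitle

\section{Introduction}

Let $\g$ be a complex semisimple Lie algebra and let $\f$ be the
positive part of its quantized enveloping algebra over $\Q(q)$. A
reduced expression $s_{i_1}\cdots s_{i_\ell}$ for the longest element
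of the Weyl group arranges the positive roots in a sequence
$\beta_1,\dots,\beta_\ell$. Recording multiplicities then identifies
the set $\KP$ of Kostant partitions with $\N^\ell$. This set indexes a
PBW basis $\{r_\lambda\}$, Lusztig's canonical basis $\{b_\lambda\}$,
and their dual bases $\{r_\lambda^*\}$ and $\{b_\lambda^*\}$; see
\cite{Lu}. The polynomials $p_{\lambda,\mu}$ defined by
$$
b_\mu=\sum_\lambda p_{\lambda,\mu}\,r_\lambda,
\qquad\text{or equivalently}\qquad
r_\lambda^*=\sum_\mu p_{\lambda,\mu}\,b_\mu^*,
$$
can be computed by an elementary recursion.

Over any field $\k$, the algebra $\f$ is categorified by the KLR
algebra $H$ of Khovanov and Lauda \cite{KL1,KL2} and Rouquier
\cite{R1}. The element $r^*_\lambda$ is the class of a {\em proper
standard module} $\bar\Delta(\lambda)$, and the heads $L(\lambda)$ of
these modules are the self-dual irreducible $H$-modules
\cite{KR,Kato,M1}. So to find the irreducible characters is to find
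the graded {\em decomposition numbers}
$$
d_{\lambda,\mu}:=[\bar\Delta(\lambda):L(\mu)].
$$
Brundan, Kleshchev and McNamara \cite{BKM} proved that the same numbers
are the multiplicities of standard modules in indecomposable
projective modules.

If $\g$ is simply-laced and $\operatorname{char}\k=0$, then
\begin{equation}\label{hope}
d_{\lambda,\mu}=p_{\lambda,\mu}
\end{equation}
by the work of Varagnolo and Vasserot \cite{VV} and Rouquier
\cite{R2}, which rests on the decomposition theorem. Neither
hypothesis can be dropped. Tsuchioka \cite{T} found a counterexample
in type G$_2$. Williamson \cite{W} found one in type A$_5$ and
characteristic $2$, thereby disproving the conjecture of Kleshchev and
Ram \cite[Conjecture 7.3]{KR} that $d_{\lambda,\mu}$ is independent of
$\k$. Two problems are left open in \cite[\S\S2.6, 4.2]{BKM}: to
bound the bad primes, and to compute irreducible characters in
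non-simply-laced types or in positive characteristic. The positive
results known to us concern special families of modules, such as those
attached to minimal pairs \cite{BKM}, determinantial modules
\cite{KKOP1}, and cluster monomials in symmetric types \cite{KKKO,M3}.

In this article we show that (\ref{hope}) is true {\em generically},
with no assumption on $\g$ or $\k$. Let $(c_{i,j})$ be the Cartan
matrix, with symmetrizers $d_i$. Write $j^+$ for the smallest $k>j$
with $i_k=i_j$. Whenever it exists, put
\begin{equation}\label{vj}
v_j:=-\eps_j-\eps_{j^+}-\sum_{j<k<j^+}c_{i_k,i_j}\eps_k\in\Z^\ell,
\end{equation}
where $\eps_1,\dots,\eps_\ell$ are the unit vectors. Both sides of
(\ref{hope}) vanish unless $\mu=\lambda+\sum_jN_jv_j$ for some
$N_j\in\N$. Our main result, Theorem~\ref{generic}, gives a constant
$c$ depending only on $\g$ such that (\ref{hope}) holds over every
field as soon as
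\begin{equation}\label{gen}
\Big|\sum_j n_jd_{i_j}(\lambda_j-\lambda_{j^+})\Big|
\;\geq\; c\,\Big(\sum_jN_j\Big)^2
\end{equation}
for all non-zero integer vectors $(n_j)$ with $0\leq n_j\leq N_j$.
Thus, once the difference $\mu-\lambda$ is fixed, all counterexamples
in all characteristics lie within a bounded distance of finitely many
hyperplanes. In particular, $p_{\lambda,\mu}$ generically has
non-negative coefficients in non-simply-laced types too.

We do not determine $d_{\lambda,\mu}$ for all of the remaining pairs,
but we do obtain bounds which are uniform in $\k$. There is a basis
$\{\theta_\lambda\}$ for $\f$, independent of $\k$, which specializes
at $q=1$ to the {\em theta basis} of Gross, Hacking, Keel and
Kontsevich \cite{GHKK}. We prove in Theorem~\ref{thetapos} that
\begin{equation}\label{floor}
[L(\lambda)]\in\theta_\lambda+\sum_{\mu\prec\lambda}\N[q,q^{-1}]\,\theta_\mu
\end{equation}
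for {\em every} $\lambda\in\KP$ and every field. For simply-laced $\g$
in characteristic zero, this says that the dual canonical basis
expands positively in the theta basis, and even that case seems to be
new. It follows from (\ref{floor}) that each ungraded decomposition
number is at most a certain count of broken lines, with equality under
the hypothesis (\ref{gen}); see Corollary~\ref{count}. All of this
remains true for any element of the Weyl group of a symmetrizable
Kac-Moody algebra, and we work in that generality.

One might hope to replace (\ref{gen}) by a lower bound on the
characteristic depending on $\g$. The appendix shows that there is no
such bound: in type A$_5$ the conjecture of Kleshchev and Ram fails for
every prime $p$, in a weight of height $8p$.

Here is the idea of the proof of the main theorems. We embed $\f$ in a
completed quantum torus in many ways, one for each chamber cut out by
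the hyperplanes. The goal is to show that $[L(\lambda)]$ is a single
monomial, up to a given order, when $\lambda$ lies deep inside the
chamber being used. Suppose this is known for $\lambda$. For small
$\nu$, the module $L(\lambda+\nu)$ is a composition factor both of
$L(\lambda)\circ L(\nu)$ and of $L(\nu)\circ L(\lambda)$. An unwanted
term occurs only in very positive degrees in one of these products,
and only in very negative degrees in the other. So it cannot occur in
$[L(\lambda+\nu)]$. This lets us move around a chamber, and a variant
lets us cross into the next one. There are two opposite chambers from
which to start, because monomials in two families of quantum minors
are known to be irreducible.

The passage between the embeddings uses the factorization formalism of
Kontsevich and Soibelman \cite{KoS}, and our way of extracting the
coefficient of a theta function comes from \cite[\S6]{GHKK}. Pointed
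families and the use of two opposite clusters are taken from Qin
\cite{Q1,Q2}. A precursor of (\ref{floor}) is the theorem of L\^e,
Thurston and Yu \cite{LTY} that Chebyshev polynomials of the first kind
give a lower bound for positive bases of skein algebras.

\vspace{2mm}
\noindent
{\em Conventions.}
Modules are graded, $q$ acts on Grothendieck groups by raising
degrees, and $\A:=\Z[q,q^{-1}]$. For $f,g\in\Q(q^{1/2})$ we write
$f\leq g$ if $g-f\in\N[q,q^{-1}]$. We let $\|f\|$ be the smallest $a$
such that $q^af$ is regular at $0$ and $q^{-a}f$ is regular at
$\infty$, with $\|0\|:=-\infty$. For a Laurent polynomial this is the
largest absolute value of an exponent. We have
$\|fg\|\leq\|f\|+\|g\|$ and $\|f+g\|\leq\max(\|f\|,\|g\|)$.

\section{KLR algebras}

This section recalls what we need about KLR algebras and quantum
minors, and places it inside a quantum torus. None of it is new. From
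now on $\g$ is any symmetrizable Kac-Moody algebra.

\subsection{Dual PBW and dual canonical bases}
Let $\{\alpha_i\mid i\in I\}$ be the simple roots, with
$\alpha_i\cdot\alpha_j=d_ic_{i,j}$ for positive integers $d_i$. We use
the normalizations of \cite[\S2]{BKM} for $\f$ and its dual integral
form $\f_\A^*$. We write $x\mapsto\overline x$ for the anti-linear
involution fixing the dual canonical basis. It satisfies
$\overline{xy}=q^{\beta\cdot\gamma}\,\overline y\,\overline x$ for $x$
and $y$ of weights $\beta$ and $\gamma$. Hence it is an
anti-automorphism for the {\em twisted product}
$$
x*y:=q^{\beta\cdot\gamma/2}xy.
$$

Fix a reduced expression $w=s_{i_1}\cdots s_{i_\ell}$ for an element
of the Weyl group. Put $w_k:=s_{i_1}\cdots s_{i_k}$ and
$\beta_k:=w_{k-1}(\alpha_{i_k})$. Let $M:=\Z^\ell$ and
$\KP:=\N^\ell$. The {\em weight} of $m\in M$ is
$\wt(m):=\sum_km_k\beta_k$. We write $m'\prec m$ if $\wt(m')=\wt(m)$
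and the last non-zero entry of $m'-m$ is negative. For
$\lambda\in\KP$, let
$$
r^*_\lambda:=q^{s_\lambda}(r^*_{\beta_\ell})^{\lambda_\ell}\cdots
(r^*_{\beta_1})^{\lambda_1},\qquad
s_\lambda:=\tfrac12\sum_kd_{i_k}\lambda_k(\lambda_k-1),
$$
where the $r^*_{\beta_k}$ are the dual root vectors. These elements
are an $\A$-basis for a bar-stable subalgebra $\f^*(w)$ of $\f^*_\A$.
There is a unique bar-invariant element
$$
b^*_\lambda\in r^*_\lambda+\sum_{\mu\prec\lambda}q\Z[q]\,r^*_\mu,
$$
and it belongs to the dual canonical basis; see \cite[\S4]{Ki}. Define
$p_{\lambda,\mu}$ by $r^*_\lambda=\sum_\mu p_{\lambda,\mu}b^*_\mu$. For
the longest element in finite type, $\f^*(w)$ is all of $\f^*_\A$.

\subsection{Proper standard modules}
Let $H$ be a KLR algebra for $\g$, over any field $\k$ and with any
admissible choice of the homogeneous polynomials in its defining
relations. By \cite{KL1,KL2}, the Grothendieck ring of finite
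dimensional $H$-modules under the induction product $\circ$ is
$\f^*_\A$, and duality induces the bar involution.

\begin{Theorem}\label{standard}
For each $k$ there is an irreducible module $L(\beta_k)$ of class
$r^*_{\beta_k}$. For $\lambda\in\KP$, the module
$$
\bar\Delta(\lambda):=q^{s_\lambda}L(\beta_\ell)^{\circ\lambda_\ell}
\circ\cdots\circ L(\beta_1)^{\circ\lambda_1}
$$
has a self-dual irreducible head $L(\lambda)$. These heads are
pairwise non-isomorphic. The other composition factors of
$\bar\Delta(\lambda)$ are shifts of modules $L(\mu)$ with
$\mu\in\KP$ and $\mu\prec\lambda$.
\end{Theorem}

\begin{proof}
See \cite[Theorem 3.1]{M1} in finite type, and \cite{TW} and
\cite[\S\S2, 4]{KKOP1} in general.
\end{proof}

So $r^*_\lambda=\sum_\mu d_{\lambda,\mu}[L(\mu)]$ with
$d_{\lambda,\mu}\geq0$. The classes $[L(\lambda)]$ form a
bar-invariant basis for $\f^*(w)$. Its structure constants are graded
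composition multiplicities, so they lie in $\N[q,q^{-1}]$.

\subsection{A quantum torus}
Define $k^+$ as in the introduction, with $k^+:=\infty$ if the letter
$i_k$ does not occur again. Let $J:=\{j\mid j^+<\infty\}$, and define
$v_j$ for $j\in J$ by (\ref{vj}). The vectors
$$
e_k:=\sum_{j\leq k,\ i_j=i_k}\eps_j\qquad(1\leq k\leq\ell)
$$
are a second basis for $M$. Give $M_\R:=\R^\ell$ the skew-symmetric
form with $\{\eps_k,\eps_j\}:=\frac12\beta_j\cdot\beta_k$ for $j<k$.

\begin{Lemma}\label{form}
For $j\in J$ and $m\in M$, we have $\wt(v_j)=0$ and
$\{v_j,m\}=d_{i_j}(m_j-m_{j^+})$. In particular,
$\{v_j,e_k\}=d_{i_j}\delta_{j,k}$.
\end{Lemma}

\begin{proof}
Let $\gamma_k$ be the weight of the vector formed by the first $k$
entries of $v_j$. Induction on $k$ shows that
$\gamma_k=w_k(\alpha_{i_j})$ for $j\leq k<j^+$, and that $\gamma_k=0$
otherwise. So $\wt(v_j)=0$, and
$2\{v_j,\eps_k\}=-(\gamma_{k-1}+\gamma_k)\cdot\beta_k$. This equals
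$2d_{i_j}$ for $k=j$ and $-2d_{i_j}$ for $k=j^+$. For any other $k$ it
is zero, since then $\gamma_k$ is the reflection of $\gamma_{k-1}$ in
$\beta_k$.
\end{proof}

It follows that the $v_j$ are linearly independent. Let
$\Gamma:=\bigoplus_{j\in J}\N v_j$, and put $|n|:=\sum_jn_j$ for
$n=\sum_jn_jv_j\in\Gamma$. For $n,n'\in\Gamma$ write $n'\leq n$ if
$n-n'\in\Gamma$. Note that $m+n\prec m$ whenever $0\neq n\in\Gamma$.
Let
$$
C^\pm:=\{x\in M_\R\mid\pm\{v_j,x\}\geq0\text{ for all }j\in J\},
\qquad M_0:=\bigoplus_{k\notin J}\Z e_k.
$$
Then $\pm e_k\in C^\pm$ for every $k$, and $\{\Gamma,M_0\}=0$.

Let $\T$ be the $\Q(q^{1/2})$-algebra with basis $\{z^m\mid m\in M\}$
and product
$$
z^mz^{m'}=q^{\{m,m'\}}z^{m+m'}.
$$
Its bar involution is the anti-linear anti-automorphism fixing every
$z^m$. Let $\widehat\T$ be the algebra of formal sums supported on
finitely many translates of $\Gamma$. An element of $\widehat\T$ is
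{\em $m$-pointed} if it has the form
$z^m+\sum_{0\neq n\in\Gamma}f_nz^{m+n}$. Such elements are invertible.
A {\em pointed family} consists of one $m$-pointed element for each
$m\in M$. Any element supported on $m+\Gamma$ has a unique, possibly
infinite, expansion in a given pointed family, and only indices in
$m+\Gamma$ occur in it.

\subsection{Quantum minors}
For $i\in I$, let $D^i_{j,k}$ be the element $b^*_\lambda$ for which
$\lambda$ is the sum of the $\eps_l$ with $j\leq l\leq k$ and $i_l=i$.
These are unipotent quantum minors, and
$D^{i_k}_{k,k}=r^*_{\beta_k}$. We call the elements
$D_k:=D^{i_k}_{1,k}=b^*_{e_k}$ the {\em initial minors}, and the
elements $D^{i_k}_{k,\ell}$ the {\em terminal minors}. The $D_k$ with
$k\notin J$ belong to both families, and are called {\em frozen}.

\begin{Theorem}\label{minors}
The following hold.
\begin{itemize}
\item[(1)] There is an algebra embedding
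$(\f^*(w),*)\hookrightarrow\T$ with $D_k\mapsto z^{e_k}$, where
$q^{1/2}$ has been adjoined. Its image is the quantum cluster algebra
with initial cluster $(z^{e_k})$ whose exchange matrix has columns
$v_j$, written in the basis $(e_k)$. The terminal minors form another
cluster.
\item[(2)] If $j<k$ and $i_j=i_k=i$, then there are $a,b\in\Z$ such
that
$$
D^i_{j,k-1}D^i_{j+1,k}=q^aD^i_{j,k}D^i_{j+1,k-1}
+q^b\prod_{h\neq i}(D^h_{j,k})^{-c_{h,i}}.
$$
\item[(3)] If $\lambda_l=0$ for all $l\geq k^+$, then
$b^*_\lambda D_k$ is a power of $q$ times $b^*_{\lambda+e_k}$.
\item[(4)] Every monomial in the terminal minors is a power of $q$
times a dual canonical basis element.
\end{itemize}
\end{Theorem}

\begin{proof}
Parts (1) and (2) are proved in \cite{GLS} for symmetric $\g$ and in
\cite{GY} in general. Our normalization of the form agrees with the
Levendorskii-Soibelman formula, by which $b^*_\lambda*b^*_\mu$ has
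leading term $q^{\{\lambda,\mu\}}b^*_{\lambda+\mu}$. Part (3) is proved
in \cite[\S6]{Ki}. Part (4) follows from (3) for $w^{-1}$ by the twist
map of \cite{KO}; it is also a special case of the main theorem of
\cite{Q2}.
\end{proof}

\begin{Theorem}[Kashiwara-Kim-Oh-Park]\label{kkop}
Up to a power of $q$, each of the following is the class of an
irreducible $H$-module: a monomial in the initial minors; a monomial
in the terminal minors; the product of $[L(\lambda)]$ and a frozen
minor, for any $\lambda\in\KP$.
\end{Theorem}

\begin{proof}
The minors are the classes of determinantial modules. These are real,
those in either family commute with each other, and the frozen ones
commute with every $L(\lambda)$. See \cite[\S4]{KKOP1},
\cite[\S5]{KKOP2} and \cite[\S4]{KKOP3}, all of which treat arbitrary
KLR algebras.
\end{proof}

We now regard $\f^*(w)$ as a subset of $\T$. The two bar involutions
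agree, because they agree on the $D_k$. For irreducible modules, the
next lemma is due to \cite{KK,KKOP3}, and the positivity argument in
its proof goes back to \cite{HL}.

\begin{Lemma}\label{pointed}
For $\lambda\in\KP$, the elements $r^*_\lambda$, $b^*_\lambda$ and
$[L(\lambda)]$ are $\lambda$-pointed.
\end{Lemma}

\begin{proof}
We first show that each minor $D^i_{j,k}$ is pointed at its own label,
by induction on $j$ and then on $k$. This is clear for $j=1$. The minor
$D^i_{j+1,k}$ is $1$ or has already been treated, unless $j<k$ and
$i_j=i_k=i$. In that case we solve the identity in
Theorem~\ref{minors}(2) for it. The labels in the first product on the
right have the same sum as those on the left. For the second product,
the sum is larger by the sum of the $v_l$ with $j\leq l<k$ and $i_l=i$.
So $D^i_{j+1,k}$ is pointed up to a power of $q^{1/2}$, and this power
is trivial by bar-invariance.

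In particular $r^*_{\beta_k}$ is $\eps_k$-pointed. The definitions of
$s_\lambda$ and of the form now show that $r^*_\lambda$ is
$\lambda$-pointed. So is $\overline{r^*_\lambda}$, which therefore
involves only the $r^*_\mu$ with $\mu\in\lambda+\Gamma$. By the usual
recursive construction, the same is true of $b^*_\lambda$.

Finally, choose $y\in\sum_k\N e_k$ so that $z^y*[L(\lambda)]$ is
supported on $\sum_k\N e_k$. Up to a power of $q^{1/2}$ this is the
class of a module, and by Theorem~\ref{kkop} so is each monomial in its
support, the latter modules being irreducible and distinct. Hence all
coefficients of $[L(\lambda)]$ lie in $\N[q^{\pm1/2}]$. There is then no
cancellation in $r^*_\lambda=\sum_\mu d_{\lambda,\mu}[L(\mu)]$, so
$[L(\lambda)]$ is supported on $\lambda+\Gamma$. This holds for all
$\lambda$, so $z^\lambda$ does not occur in $[L(\mu)]$ for
$\mu\prec\lambda$. Its coefficient in $[L(\lambda)]$ must therefore be
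$1$.
\end{proof}

Put $L_\lambda:=[L(\lambda)]$. By Theorems~\ref{minors}(3) and
\ref{kkop}, the bases $(L_\lambda)$ and $(b^*_\lambda)$ extend uniquely
to pointed families indexed by $M=\KP+M_0$ such that
\begin{equation}\label{translate}
L_{m+y}=q^{-\{m,y\}}L_mz^y,\qquad b^*_{m+y}=q^{-\{m,y\}}b^*_mz^y
\qquad(y\in M_0).
\end{equation}
For $m\in C^-\cap M$, let $u_m$ be the $m$-pointed monomial in the
terminal minors, allowing negative powers of the frozen ones. Then
\begin{equation}\label{ucomm}
u_mu_{m'}=q^{\{m,m'\}}u_{m+m'}.
\end{equation}
The results above show that
\begin{equation}\label{cones}
L_m=b^*_m=z^m\quad(m\in C^+\cap M),\qquad
L_m=b^*_m=u_m\quad(m\in C^-\cap M).
\end{equation}
They also show that, for all $m,y\in M$, we have in $\T$
\begin{equation}\label{positive}
L_mL_y=q^{\{m,y\}}\sum_{n\in\Gamma}c_n(m,y)L_{m+y+n},\qquad
c_0(m,y)=1,\quad c_n(m,y)\geq0.
\end{equation}
The dual canonical basis need not satisfy (\ref{positive}). It has
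the following property instead, which is due to Qin \cite{Q2}.

\begin{Lemma}\label{triangular}
For $m\in M$ and $y\in C^+\cap M$, we have
$$
q^{-\{m,y\}}b^*_mz^y\in b^*_{m+y}
+\sum_{0\neq n\in\Gamma}q\Z[q]\,b^*_{m+y+n}.
$$
\end{Lemma}

\begin{proof}
For $\lambda\in\KP$, let
$P_\lambda:=b^*_\lambda+\sum q\Z[q]b^*_{\lambda+n}
=r^*_\lambda+\sum q\Z[q]r^*_{\lambda+n}$, summing over all
$0\neq n\in\Gamma$ with $\lambda+n\in\KP$. By (\ref{translate}) it
suffices to show that
$P_\lambda*D_k\subseteq q^{\{\lambda,e_k\}}P_{\lambda+e_k}$. Since
$\{n,e_k\}\in\N$ for $n\in\Gamma$, it is enough to check that
$r^*_\lambda*D_k\in q^{\{\lambda,e_k\}}P_{\lambda+e_k}$ for all
$\lambda$. If $\lambda$ is supported on $\{1,\dots,k\}$, expand
$r^*_\lambda$ in the dual canonical basis and use
Theorem~\ref{minors}(3). In general, write
$\lambda=\lambda'+\lambda''$, with $\lambda'$ supported on
$\{1,\dots,k\}$ and $\lambda''$ on its complement. In $\f$ we have
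$r^*_{\lambda''}r^*_\mu=r^*_{\lambda''+\mu}$ for every $\mu$ supported
on $\{1,\dots,k\}$. So the result for $\lambda'$ gives the result for
$\lambda$ up to a power of $q^{1/2}$, which is determined by
Lemma~\ref{pointed}.
\end{proof}

\section{Wall-crossing}\label{secwall}

In this section we construct automorphisms of $\widehat\T$ indexed by
chambers, and study their effect on the elements $L_m$. From now on
all products are taken in $\widehat\T$. The only properties of the
pointed family $(L_m)$ used here are (\ref{cones}) and
(\ref{positive}).

\subsection{From one cone to the other}
Let $e:=-(e_1+\cdots+e_\ell)$, which lies in the interior of $C^-$.
Write $u_e=\sum_{n\in\Gamma}g_nz^{e+n}$; this is a finite sum. Fix an
integer $\kappa\geq1$ such that
\begin{equation}\label{kappa}
d_{i_j}\leq\kappa,\qquad|\{v_j,v_k\}|\leq2\kappa,\qquad
\|g_n\|\leq\kappa|n|^2
\end{equation}
for all $j,k\in J$ and $n\in\Gamma$. This constant depends only on
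$\g$ and the reduced expression. Let $G$ be the set of $0$-pointed
series $\sum_{n\in\Gamma}f_nz^n$ with $\|f_n\|\leq\kappa|n|^2$ for all
$n$. It is a group, because
\begin{equation}\label{quad}
\kappa|n|^2+\kappa|n'|^2+|\{n,n'\}|\leq\kappa|n+n'|^2.
\end{equation}

\begin{Lemma}\label{E}
There is a unique $E\in G$ such that $Eu_mE^{-1}=z^m$ for all
$m\in C^-\cap M$.
\end{Lemma}

\begin{proof}
For $E=\sum_nE_nz^n$, the equation $Eu_e=z^eE$ says that
$$
\big(q^{\{e,n\}}-q^{\{n,e\}}\big)E_n
=\sum_{\substack{n'+n''=n\\ n''\neq0}}q^{\{n',e+n''\}}E_{n'}g_{n''}.
$$
As $\{n,e\}\neq0$ for $n\neq0$, there is a unique solution with
$E_0=1$. Division by the factor on the left lowers $\|\cdot\|$ by
$|\{n,e\}|$, and $|\{n',e\}|\leq|\{n,e\}|$. So $E\in G$ by (\ref{quad})
and induction. Now let $m\in C^-\cap M$. The element $f:=Eu_mE^{-1}$ is
$m$-pointed, and $z^ef=q^{2\{e,m\}}fz^e$ by (\ref{ucomm}). This forces
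$f=z^m$, again because $\{n,e\}\neq0$ for $n\neq0$.
\end{proof}

For $x\in M_\R$, let $G_x^+$, $G_x^0$ and $G_x^-$ be the subgroups of
$G$ consisting of the series whose non-constant terms $z^n$ satisfy
$\{n,x\}>0$, $\{n,x\}=0$ and $\{n,x\}<0$, respectively. Every
$F\in G$ factors uniquely as
$$
F=F_x^+F_x^0F_x^-
$$
with factors in these three subgroups. Indeed, the coefficient of
$z^n$ on the right is its coefficient in exactly one of the factors,
plus an expression in coefficients with indices $n'<n$. The required
bounds follow from (\ref{quad}). Define an automorphism of
$\widehat\T$ by
$$
\iota_x(f):=E_x^-f(E_x^-)^{-1}.
$$
It preserves the set of $m$-pointed elements. It is the identity for
$x$ in the interior of $C^+$, and it is conjugation by $E$ for $x$ in
the interior of $C^-$.

\subsection{Chambers and theta functions}
Let $0\neq N\in\Gamma$. An {\em $N$-chamber} is a connected component
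of the complement in $M_\R$ of the finitely many hyperplanes
$$
n^\perp:=\{x\in M_\R\mid\{n,x\}=0\}\qquad(0\neq n\leq N).
$$
The {\em depth} of $x\in M_\R$ is
$$
\delta_N(x):=\min_{0\neq n\leq N}|\{n,x\}|.
$$
For $F,F'\in G$, write $F\equiv F'$ if the coefficients of $z^n$ agree
for all $n\leq N$. This relation is compatible with products.

\begin{Lemma}\label{cross}
Let $\sigma$ be an $N$-chamber, $y\in\sigma$ and
$x\in\overline\sigma$. Then $E_y^-\equiv AE_x^-$ for some
$A\in G_x^0$. In particular, $E_y^-\equiv E_x^-$ if $x\in\sigma$.
\end{Lemma}

\begin{proof}
Factor $E_x^0$ with respect to $y$, as $A^+A^0A^-$. The recursion shows
that all three factors lie in $G_x^0$, and $A^0\equiv1$. So
$E\equiv(E_x^+A^+)(A^-E_x^-)$. For $0\neq n\leq N$, the monomial $z^n$
can occur in the first bracket only if $\{n,y\}>0$, and in the second
only if $\{n,y\}<0$. The recursion now gives $E_y^-\equiv A^-E_x^-$.
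\end{proof}

We write $\iota_\sigma$ for $\iota_y$, where $y$ is any point of
$\sigma$. If $f$ is supported on $m+\Gamma$ and $n\leq N$, the
coefficient of $z^{m+n}$ in $\iota_\sigma(f)$ does not depend on this
choice.

For $m\in M$ and $f\in\widehat\T$, let $\tau_m(f)$ be the coefficient
of $z^m$ in $\iota_m(f)$. These functionals are unitriangular with
respect to the monomials. So there is a unique pointed family
$(\theta_m)_{m\in M}$ with $\tau_m(\theta_{m'})=\delta_{m,m'}$, and
$$
f=\sum_{m\in M}\tau_m(f)\,\theta_m
$$
for every $f\in\widehat\T$. We call the $\theta_m$ {\em quantum theta
functions}; the name is justified in \S\ref{ssbroken}. Their
definition does not involve $H$. They satisfy the analogue of
(\ref{translate}), since for $y\in M_0$ the monomial $z^y$ commutes with
$G$ and $\iota_{x+y}=\iota_x$.

\begin{Lemma}\label{tau}
Let $f$ be supported on $m+\Gamma$, and let $\sigma$ be an $N$-chamber
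whose closure contains $m+N$. Then $\tau_{m+N}(f)$ is the coefficient
of $z^{m+N}$ in $\iota_\sigma(f)$.
\end{Lemma}

\begin{proof}
Put $x:=m+N$. By Lemma~\ref{cross}, the coefficient in question is the
constant term of $z^{-x}A\,\iota_x(f)A^{-1}$ for some $A\in G_x^0$. The
series $A$ commutes with $z^{-x}$, and taking the constant term is a
trace on $\widehat\T$.
\end{proof}

\subsection{The propagation argument}
For an $N$-chamber $\sigma$, $n\leq N$ and $m\in M$, let
$a_n^\sigma(m)$ be the coefficient of $z^{m+n}$ in $\iota_\sigma(L_m)$.
Thus $a_0^\sigma(m)=1$. A priori, the other coefficients are only
rational functions. The following theorem is the heart of the article.

\begin{Theorem}\label{key}
Let $\sigma$ be an $N$-chamber and let $0\neq n\leq N$.
\begin{itemize}
\item[(1)] If $m\in\sigma\cap M$ and $\delta_N(m)\geq4\kappa|N|^2$,
then $a_n^\sigma(m)=0$.
\item[(2)] Let $y\in M$. For all $m\in\sigma\cap M$ of sufficiently
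large depth, we have
$$
a_n^\sigma(y)=q^{\{n,m\}}c_n(m,y)=q^{-\{n,m\}}c_n(y,m).
$$
In particular, $a_n^\sigma(y)\geq0$.
\end{itemize}
\end{Theorem}

\begin{proof}
Put $K:=|N|$ and $R_t:=3\kappa K^2+t\kappa K$ for $0\leq t\leq K$.
Consider the following statement, which implies (1):
$$
S(\sigma,n):\qquad a_n^\sigma(m)=0\text{ for all }m\in\sigma\cap M
\text{ with }\delta_N(m)\geq R_{|n|}.
$$

\vspace{1mm}
\noindent{\em Step 1: two identities.}
Suppose that $m\in M$ satisfies $a_{n'}^\sigma(m)=0$ for all
$0\neq n'\leq n$, and let $y\in M$. Apply $\iota_\sigma$ to the
expansions (\ref{positive}) of $L_mL_y$ and $L_yL_m$, and take the
coefficient of $z^{m+y+n}$. This gives
\begin{equation}\label{two}
\begin{aligned}
q^{-\{n,m\}}a_n^\sigma(y)&=\sum_{n'\leq n}c_{n'}(m,y)\,a^\sigma_{n-n'}(m+y+n'),\\
q^{\{n,m\}}a_n^\sigma(y)&=\sum_{n'\leq n}c_{n'}(y,m)\,a^\sigma_{n-n'}(m+y+n').
\end{aligned}
\end{equation}
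Suppose that $S(\sigma,n')$ holds for all $0\neq n'\leq n$. For fixed
$y$ and $m\in\sigma$ of large depth, all of the points $m+y+n'$ lie in
$\sigma$ and have depth at least $R_K$. Then only the terms with $n'=n$
survive in (\ref{two}), which proves (2) for $\sigma$ and $n$.

So it suffices to prove $S(\sigma,n)$ for all $\sigma$ and $n$. We use
induction on $t:=|n|$. Call $m\in M$ {\em deep} if
$\delta_N(m)\geq R_{t-1}$. By induction and the previous paragraph, we
know the following for every $\sigma$ and every $0\neq n'<n$:
$a^\sigma_{n'}(y)\geq0$ for all $y\in M$, and $a^\sigma_{n'}(m)=0$ for
all deep $m\in\sigma$.

\vspace{1mm}
\noindent{\em Step 2: a vanishing criterion.}
Let $m\in\sigma$ be deep with $a_n^\sigma(m)=0$, and let $y\in M$. We
claim that
\begin{equation}\label{squeeze}
a_n^\sigma(m+y)\geq0\ \text{ and }\ |\{n,m\}|>\|a_n^\sigma(y)\|
\quad\Longrightarrow\quad a_n^\sigma(m+y)=0.
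\end{equation}
The identities (\ref{two}) apply, and all their terms with $n'\neq0$
lie in $\N[q,q^{-1}]$. Hence
$$
0\leq a_n^\sigma(m+y)\leq q^{-\{n,m\}}a_n^\sigma(y),\qquad
0\leq a_n^\sigma(m+y)\leq q^{\{n,m\}}a_n^\sigma(y).
$$
Both upper bounds are therefore Laurent polynomials. One involves only
positive powers of $q$ and the other only negative powers. This proves
(\ref{squeeze}).

\vspace{1mm}
\noindent{\em Step 3: moving within a chamber.}
We claim that $S(\sigma,n)$ holds provided that
\begin{itemize}
\item[(a)] $a_n^\sigma(m)\geq0$ for all deep $m\in\sigma$;
\item[(b)] $a_n^\sigma(m_0)=0$ for some $m_0\in\sigma\cap M$ with
$\delta_N(m_0)\geq R_t$.
\end{itemize}
First let $y=\pm e_k$. By (\ref{cones}) and Lemma~\ref{E}, we have
$\iota_\sigma(L_y)=Fz^yF^{-1}$ for some $F\in G$. So (\ref{kappa}),
(\ref{quad}) and Lemma~\ref{form} give
$$
\|a_n^\sigma(\pm e_k)\|\leq\kappa K^2+\kappa K<R_0.
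$$
Now let $m\in\sigma\cap M$ have depth at least $R_t$. Every point of the
segment from $m_0$ to $m$ lies in $\sigma$ and has depth at least $R_t$.
Round down the coordinates of these points with respect to the basis
$(e_k)$, making simultaneous jumps one at a time. This produces a path
in $M$ from $m_0$ to $m$ with steps $\pm e_k$. Each of its vertices
differs from a point of the segment by at most $1$ in each coordinate.
Such a change alters $\{n',\cdot\}$ by at most $\kappa K$ for
$n'\leq N$. So all of the vertices lie in $\sigma$ and are deep.
Applying (\ref{squeeze}) to each step in turn, we get
$a_n^\sigma(m)=0$.

\vspace{1mm}
\noindent{\em Step 4: two starting chambers.}
Let $\sigma^\pm$ be the $N$-chamber containing the interior of $C^\pm$.
By (\ref{cones}) and Lemma~\ref{E}, we have
$\iota_{\sigma^\pm}(L_m)=z^m$ for all $m\in C^\pm\cap M$. This gives
(b). Given $y\in M$, choose $m\in C^\pm\cap M$ such that
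$m+y+n'\in C^\pm$ for all $n'\leq n$. Then (\ref{two}) shows that
$a_n^{\sigma^\pm}(y)\geq0$, which gives (a). So $S(\sigma^+,n)$ and
$S(\sigma^-,n)$ hold.

\vspace{1mm}
\noindent{\em Step 5: crossing a wall.}
Suppose that $S(\sigma,n)$ holds, so that $a_n^\sigma(y)\geq0$ for all
$y\in M$ by Step~1. Let $\sigma'$ be an $N$-chamber which shares with
$\sigma$ a wall not contained in $n^\perp$. This wall is a rational cone,
so we can choose $x\in\overline\sigma\cap\overline{\sigma'}\cap M$ with
$\{n,x\}\neq0$. We check (a) and (b) for $\sigma'$.

By Lemma~\ref{cross}, the coefficients $a^\sigma_{n'}(m)$ are obtained
by conjugating $\iota_{\sigma'}(L_m)$ by some $A\in G_x^0$. Let
$m\in\sigma'$ be deep. Then $\iota_{\sigma'}(L_m)$ is
$z^m+a_n^{\sigma'}(m)z^{m+n}$, apart from terms $z^{m+n'}$ with
$n'\not\leq n$. The monomial $z^{m+n}$ does not occur in $Az^mA^{-1}$,
because $\{n,x\}\neq0$. Hence
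\begin{equation}\label{same}
a_n^{\sigma'}(m)=a_n^\sigma(m)\geq0\qquad\text{for all deep }m\in\sigma'.
\end{equation}
This is (a). For (b), pick lattice points $m_1\in\sigma$ and
$m_2\in\sigma'$ of depth at least $R_t$. For $k\in\N$, the points
$m_1+kx$ and $m_2+kx$ lie in $\sigma$ and $\sigma'$, respectively, and
still have depth at least $R_t$. As $k$ grows, $|\{n,m_1+kx\}|$ tends
to infinity. So for large $k$ we can apply (\ref{squeeze}) in the
chamber $\sigma$, with $m:=m_1+kx$ and $y:=m_2-m_1$. It shows that
$a_n^\sigma(m_2+kx)=0$. By (\ref{same}) this proves (b). Thus
$S(\sigma',n)$ holds.

\vspace{1mm}
The chambers $\sigma^+$ and $\sigma^-$ lie on opposite sides of
$n^\perp$. Any $N$-chamber is on the same side as one of them, and a
general segment joining the two crosses only walls of the kind treated
in Step~5. This completes the induction.
\end{proof}

\begin{Remark}\rm
Apart from (\ref{cones}) and (\ref{positive}), we used only the
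relation $\{v_j,e_k\}=d_{i_j}\delta_{j,k}$ and the existence of
pointed Laurent polynomials $u_m$ satisfying (\ref{ucomm}). So
Theorem~\ref{key} applies to any quantum cluster algebra in which $C^-$
is the cone of $g$-vectors of a cluster. It holds for any pointed basis
which has non-negative structure constants and contains the cluster
monomials of this cluster and of the initial one.
\end{Remark}

\section{Decomposition numbers}

We now return to KLR algebras. First we deduce the bounds which hold
for all Kostant partitions. Then we show that they are attained
generically, and that the canonical basis attains them too.

\subsection{Irreducible characters and theta functions}

\begin{Theorem}\label{thetapos}
The elements $\{\theta_\lambda\mid\lambda\in\KP\}$ form a bar-invariant
$\A$-basis for $\f^*(w)$. For every KLR algebra $H$ for $\g$, over any
field, and every $\lambda\in\KP$, we have
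$$
[L(\lambda)]=\theta_\lambda+\sum_{\mu\in\KP,\ \mu\prec\lambda}
a_{\lambda,\mu}\,\theta_\mu
$$
with bar-invariant coefficients $a_{\lambda,\mu}\in\N[q,q^{-1}]$.
\end{Theorem}

\begin{proof}
Let $\mu=\lambda+N$ with $0\neq N\in\Gamma$, and put
$a_{\lambda,\mu}:=\tau_\mu(L_\lambda)$. Let $\sigma$ be any $N$-chamber
whose closure contains $\mu$. By Lemma~\ref{tau} and
Theorem~\ref{key}(2),
\begin{equation}\label{stable}
a_{\lambda,\mu}=q^{\{N,\nu\}}c_N(\nu,\lambda)
=q^{-\{N,\nu\}}c_N(\lambda,\nu)
\end{equation}
for all $\nu\in\sigma\cap M$ of sufficiently large depth. So
$a_{\lambda,\mu}\geq0$. Applying the bar involution to
(\ref{positive}) shows that
$c_N(\lambda,\nu)=\overline{c_N(\nu,\lambda)}$. Hence $a_{\lambda,\mu}$
is bar-invariant.

Next we show that $a_{\lambda,\mu}=0$ if $\mu\notin\KP$. In that case
there is an index $k$ such that $\mu_k<0$, and $\mu_k\leq\mu_j$ for all
$j$ with $i_j=i_k$. Consider the open cone defined by the inequalities
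$x_k<x_j$ for all $j\neq k$ with $i_j=i_k$. Its closure contains $\mu$,
so we can choose $\sigma$ to meet it, and then choose $\nu$ inside it.
Adding an element of $M_0$ to $\nu$ changes neither its chamber nor its
depth. So we may also assume that $\nu\in\KP$ and $\nu_k=0$. Then
$L_\nu L_\lambda$ is a combination of the $L_m$ with $m\in\KP$, whereas
$\nu+\mu\notin\KP$. Thus $c_N(\nu,\lambda)=0$, as required.

There are only finitely many elements of $\KP$ of each weight. So the
remaining assertions follow on inverting the unitriangular matrix
$(a_{\lambda,\mu})$, where $a_{\lambda,\lambda}:=1$.
\end{proof}

Formula (\ref{stable}) gives a meaning to these coefficients. Up to a
degree shift, $a_{\lambda,\mu}$ is the composition multiplicity
$[L(\nu)\circ L(\lambda):L(\nu+\mu)]$ for any $\nu\in\KP$ lying
sufficiently deep in a chamber next to $\mu$.

Now let $t_{\lambda,\mu}:=\tau_\mu(r^*_\lambda)$ be the coefficient of
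$\theta_\mu$ in $r^*_\lambda$. It does not depend on $H$, and the
recursions in \S\ref{secwall} compute it in finitely many steps.

\begin{Corollary}\label{bounds}
For all $\lambda,\mu\in\KP$, we have
$d_{\lambda,\mu}\leq t_{\lambda,\mu}$ and
$a_{\lambda,\mu}\leq t_{\lambda,\mu}$. If $\lambda$ is such that
$t_{\lambda,\mu}\in q\Z[q]$ for all $\mu\neq\lambda$, then
$[L(\lambda)]=\theta_\lambda$ over every field.
\end{Corollary}

\begin{proof}
We have $t_{\lambda,\mu}=\sum_\nu d_{\lambda,\nu}a_{\nu,\mu}$, and all
terms lie in $\N[q,q^{-1}]$. For the last statement, note that
$q\Z[q]$ contains no non-zero bar-invariant element.
\end{proof}

\subsection{Generic pairs}
For $m\in M$ and $N\in\Gamma$, we call the pair $(m,m+N)$ {\em generic}
if $N=0$ or $\delta_N(m)\geq4\kappa|N|^2$. By Lemma~\ref{form}, this is
the condition (\ref{gen}) with $c:=4\kappa$. In finite type there are
finitely many reduced expressions, so one $c$ serves for all of them.

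Suppose that $(m,m+N)$ is generic. The inequality
$|\{n,n'\}|\leq2\kappa|n||n'|$ shows that $(m,m+n)$ and $(m+n,m+N)$ are
generic for every $n\leq N$. For $N\neq0$, it also shows that $m$ and
$m+N$ lie in the same $N$-chamber.

\begin{Lemma}\label{vanish}
If $(m,m+N)$ is generic and $N\neq0$, then
$$
\tau_{m+N}(L_m)=0=\tau_{m+N}(b^*_m).
$$
\end{Lemma}

\begin{proof}
Let $\sigma$ be the $N$-chamber containing $m$ and $m+N$. The first
equality follows from Lemma~\ref{tau} and Theorem~\ref{key}(1).

We prove the second by induction on $|N|$. Write $m=y'+y$ with
$y'\in C^-\cap M$ and $y\in C^+\cap M$, and let
$f:=q^{-\{y',y\}}u_{y'}z^y$. By (\ref{cones}), Lemma~\ref{triangular}
and the induction hypothesis,
$$
\tau_{m+N}(f)\in\tau_{m+N}(b^*_m)+q\Z[q].
$$
Theorem~\ref{thetapos} and translation by $M_0$ show that
$\tau_{m+N}(b^*_m)$ is a bar-invariant Laurent polynomial. So it
suffices to prove that $\tau_{m+N}(f)$ vanishes at $q=0$.

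Choose $x\in\sigma$ such that $\{n,x\}\neq0$ for all
$0\neq n\in\Gamma$. Then $E=E_x^+E_x^-$, and Lemma~\ref{E} gives
$$
\iota_x(f)=q^{-\{y',y\}}(E_x^+)^{-1}\,z^{y'}\,E\,z^y\,(E_x^-)^{-1}.
$$
By Lemma~\ref{tau}, $\tau_{m+N}(f)$ is the coefficient of $z^{m+N}$ in
this product. Take terms $z^{n_1}$, $z^{n_2}$ and $z^{n_3}$ from the
three series, with $n_1+n_2+n_3=N$. By (\ref{quad}), they contribute
$q^sh$, where $\|h\|\leq\kappa|N|^2$ and
$$
s=\{n_1,m\}+\{n_2,y-y'\}-\{n_3,m\}.
$$
The first and third summands equal $|\{n_1,m\}|$ and $|\{n_3,m\}|$,
since $m$ and $x$ lie in the same $N$-chamber. The second is at least
$|\{n_2,m\}|$, since $\{n_2,y\}\geq0\geq\{n_2,y'\}$. Some $n_i$ is
non-zero, so $s\geq\delta_N(m)>\kappa|N|^2$. Hence $q^sh$ vanishes at
$q=0$.
\end{proof}

\begin{Theorem}\label{generic}
Let $H$ be any KLR algebra for $\g$, over any field, and let
$\lambda,\mu\in\KP$. If $\mu\notin\lambda+\Gamma$, then
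$d_{\lambda,\mu}=p_{\lambda,\mu}=0$. If $(\lambda,\mu)$ is generic, then
$$
[\bar\Delta(\lambda):L(\mu)]=p_{\lambda,\mu}=t_{\lambda,\mu}.
$$
In particular, this decomposition number does not depend on the field,
and $p_{\lambda,\mu}\in\N[q]$.
\end{Theorem}

\begin{proof}
By Lemma~\ref{pointed}, only indices $\nu\in\lambda+\Gamma$ occur in
$$
r^*_\lambda=\sum_\nu d_{\lambda,\nu}L_\nu=\sum_\nu p_{\lambda,\nu}b^*_\nu.
$$
Suppose that $(\lambda,\mu)$ is generic, and apply $\tau_\mu$. Only
those $\nu$ with $\mu\in\nu+\Gamma$ can contribute, and for these the
pair $(\nu,\mu)$ is generic. So by Lemma~\ref{vanish} only the terms
with $\nu=\mu$ survive.
\end{proof}

In finite type, \cite{BKM} shows that $d_{\lambda,\mu}$ is also the
multiplicity of the standard module $\Delta(\lambda)$ in the projective
cover of $L(\mu)$. So these multiplicities are generically given by the
canonical basis as well. There is a similar result for products.

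\begin{Corollary}
Let $\lambda,\mu\in\KP$ and $N\in\Gamma$, with
$\nu:=\lambda+\mu+N\in\KP$. Suppose that $(\lambda,\lambda+N)$,
$(\mu,\mu+N)$ and $(\lambda+\mu,\nu)$ are generic. Then
$[L(\lambda)\circ L(\mu):L(\nu)]$ is the coefficient of $b^*_\nu$ in the
product of $b^*_\lambda$ and $b^*_\mu$ in $\f$.
\end{Corollary}

\begin{proof}
We may use the twisted product. By Lemma~\ref{vanish}, the two
coefficients to be compared are then $\tau_\nu(L_\lambda L_\mu)$ and
$\tau_\nu(b^*_\lambda b^*_\mu)$. The same lemma shows that $L_\lambda$
and $b^*_\lambda$ differ from $\theta_\lambda$ only in terms
$z^{\lambda+n}$ with $n\not\leq N$, and likewise for $\mu$. So both
coefficients equal $\tau_\nu(\theta_\lambda\theta_\mu)$.
\end{proof}

\subsection{Broken lines}\label{ssbroken}
It remains to relate the $\theta_m$ to the theta functions of
\cite{GHKK}. In this subsection we specialize $q^{1/2}$ to $1$. We
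recall the facts needed from \cite{GHKK}.

As the $v_j$ are linearly independent, the initial seed has a
consistent scattering diagram in $M_\R$. Each wall lies in a hyperplane
$n^\perp$ with $0\neq n\in\Gamma$, and crossing it multiplies each $z^m$
by a power series in $z^n$ with constant term $1$. For general
$x\in M_\R$, let $\vartheta_{x,m}$ be the sum of the final monomials of
the broken lines with initial exponent $m$ and endpoint $x$. It is
$m$-pointed. The theta function $\vartheta_m$ is $\vartheta_{x,m}$ for
$x$ in the interior of $C^+$. When $x$ moves along a path,
$\vartheta_{x,m}$ changes by the corresponding product of
wall-crossings \cite[Theorem 3.5]{GHKK}. A cluster monomial with
$g$-vector $m$ equals $\vartheta_m$, and $\vartheta_{x,m}=z^m$ for $x$ in
the interior of the cone of its cluster
\cite[Corollary 3.9, Theorem 4.9]{GHKK}.

\begin{Proposition}\label{ghkk}
For $m\in M$ and general $x\in M_\R$, the elements $\theta_m$ and
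$\iota_x(\theta_m)$ specialize to $\vartheta_m$ and $\vartheta_{x,m}$.
\end{Proposition}

\begin{proof}
By Theorem~\ref{key}(2), the coefficients of each $\iota_x(z^{e_k})$
are Laurent polynomials. So $\iota_x$ can be specialized. In particular
this applies to conjugation by $E$, which we denote by $\iota$. Let
$P^\pm$ be the group of continuous automorphisms of the specialized
torus which multiply each $z^m$ by a $0$-pointed series whose
non-constant terms $z^n$ satisfy $\pm\{n,x\}>0$. Then $\iota_x\in P^-$
and $\iota\circ\iota_x^{-1}\in P^+$.

A general line through $x$ with direction close to $e$ runs from $C^+$
to $C^-$ and meets each hyperplane $n^\perp$ once. Let $\phi$ and $\phi'$
be the products of the wall-crossings before and after $x$. Then
$\phi\in P^-$ and $\phi'\in P^+$. The $u_m$ are cluster monomials, so
$\phi'\circ\phi$ sends $u_m$ to $z^m$ for all $m\in C^-\cap M$. Hence
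$\phi'\circ\phi=\iota$. Since $P^+\cap P^-$ is trivial, it follows that
$\phi=\iota_x$. Thus $\iota_x(\vartheta_m)=\vartheta_{x,m}$.

By Lemma~\ref{tau}, it is now enough to show that $z^{m+N}$ does not
occur in $\vartheta_{x,m}$ when $N\neq0$ and $x$ lies in an $N$-chamber
$\sigma$ whose closure contains $m+N$. A broken line with this final
exponent must bend, and can do so only on hyperplanes $n^\perp$ with
$n\leq N$. But its last segment lies in the ray $x+\R_{\geq0}(m+N)$,
which is contained in $\sigma$. So there is no such broken line.
\end{proof}

For symmetric $\g$, the same argument without specialization identifies
the $\theta_m$ with the quantum theta functions of Davison and Mandel
\cite{DM}.

\begin{Corollary}\label{count}
Let $\lambda,\mu\in\KP$ with $\mu=\lambda+N$ and $0\neq N\in\Gamma$. Let
$x$ be a general point of an $N$-chamber whose closure contains $\mu$.
Over any field, the ungraded multiplicity of $L(\mu)$ in
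$\bar\Delta(\lambda)$ is at most the coefficient of $z^\mu$ in
$$
\vartheta_{x,\eps_1}^{\lambda_1}\cdots\vartheta_{x,\eps_\ell}^{\lambda_\ell}.
$$
Equality holds if $(\lambda,\mu)$ is generic. For fixed $N$, the generic
multiplicities are given on each $N$-chamber by a polynomial in
$\lambda$ of degree at most $|N|$.
\end{Corollary}

\begin{proof}
The dual root vector $r^*_{\beta_k}$ is a cluster variable
\cite{GLS,GY}, so it specializes to $\vartheta_{\eps_k}$. Hence the
stated coefficient is the value of $t_{\lambda,\mu}$ at $q=1$, by
Lemma~\ref{tau} and Proposition~\ref{ghkk}. Now use
Corollary~\ref{bounds} and Theorem~\ref{generic}. The last assertion
follows from the multinomial theorem.
\end{proof}

\appendix
\section*{Appendix: Bad primes in type A$_5$}
\setcounter{section}{1}
\setcounter{Proposition}{0}

Here we show that (\ref{hope}) has exceptions in every positive
characteristic, with the type held fixed. For $k=2$ the following
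theorem is Williamson's example \cite{W}, which comes from the
singularity of Kashiwara and Saito \cite{KS}. The calculation of the
intersection form is modelled on one made by McNamara for Schubert
varieties \cite{M2}.

\begin{Theorem}\label{bad}
Let $\g$ be of type $\mathrm A_5$, let $k\geq2$, and put
$\alpha:=k(\alpha_1+2\alpha_2+2\alpha_3+2\alpha_4+\alpha_5)$. If the
characteristic of $\k$ is a prime dividing $k$, then the irreducible
characters of $H$ of weight $\alpha$ are not the same as in
characteristic zero.
\end{Theorem}

\begin{proof}
Let $\mathcal R$ be the space of complex representations of the quiver
$1\to2\to3\to4\to5$ on a graded vector space $V$ of dimension vector
$\alpha$. Let $\pi:X\to\mathcal R$ be the projection from the smooth
variety of representations equipped with a flag of subrepresentations
of some fixed dimension vectors. We use the geometric description of
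$H$ from \cite{VV,Ma,W}. The complex $\pi_*\k$ corresponds to a
projective module whose class is a monomial in divided powers, not
depending on $\k$. The indecomposable projective modules correspond to
the parity sheaves $\mathcal E(O,\k)$, one for each orbit
$O\subseteq\mathcal R$. Let $S$ be a normal slice to $O$ at a point
$x$. By \cite[\S3]{JMW}, the total multiplicity of shifts of
$\mathcal E(O,\k)$ in $\pi_*\k$ is the rank over $\k$ of the
intersection form on the homology of $\pi^{-1}(x)$ inside
$\pi^{-1}(S)$.

Suppose that the irreducible characters over $\k$ and over $\Q$ agree.
Then so do the classes of the indecomposable projective modules. The
class of $\mathcal E(O,\k)$ determines the Euler characteristics of its
stalks, hence determines $O$. So each of the above intersection forms
has the same rank over $\k$ as over $\Q$. We exhibit one which does not.

Let $U^{12},U^{24},U^{33},U^{45}$ be copies of $\C^k$, and let $V_i$ be
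the direct sum of those $U^{ab}$ with $a\leq i\leq b$. Take linear maps
$$
A:U^{12}\to U^{24},\quad B:U^{12}\to U^{33},\quad
C:U^{24}\to U^{45},\quad D:U^{33}\to U^{45}.
$$
They define a representation in which $V_1\to V_2$ is the inclusion,
$V_4\to V_5$ is the projection, and the two middle maps are
$$
(u,v)\mapsto(Au+v,Bu),\qquad(v,v')\mapsto(v,Cv+Dv').
$$
Let $S$ be the space of these representations, and let $x$ be its
origin. Then $x$ is the sum of $k$ copies of each of the indecomposable
representations supported on $[1,2]$, $[2,4]$, $[3,3]$ and $[4,5]$. The
maps $A,B,C,D$ account for the four non-zero groups of extensions
between these. So $S$ is a normal slice to the orbit of $x$.

Consider flags $F^1\subset F^2\subset F^3\subset F^4$ of dimension
vectors
\begin{gather*}
(k-1,k-1,0,0,0),\qquad(k,k,2,1,0),\\
(k,2k,k+1,k,1),\qquad(k,2k,2k,k+1,1).
\end{gather*}
Examining $F^1,F^3,F^2,F^4$ in that order, one finds that any such flag
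over a point of $S$ has the form
\begin{align*}
F^1&=(Y,Y,0,0,0),&F^3&=(V_1,V_2,U^{24}\oplus l_2,\operatorname{graph}C,l_3),\\
F^2&=(V_1,U^{12},l_1\oplus l_2,l_1,0),&F^4&=(V_1,V_2,V_3,U^{24}\oplus l_3,l_3).
\end{align*}
Here $Y\subset U^{12}$ is a hyperplane, and $l_1\subset U^{24}$,
$l_2\subset U^{33}$, $l_3\subset U^{45}$ are lines, subject only to
\begin{gather*}
AY=BY=0,\qquad\im A\subseteq l_1,\qquad\im B\subseteq l_2,\\
Cl_1=Dl_2=0,\qquad\im C+\im D\subseteq l_3.
\end{gather*}
So $\pi^{-1}(x)\cong(\mathbb P^{k-1})^4$, and $\pi^{-1}(S)$ is the total
space of the vector bundle
$$
\operatorname{Hom}(U^{12}/Y,\,l_1\oplus l_2)\oplus
\operatorname{Hom}(U^{24}/l_1\oplus U^{33}/l_2,\,l_3)
$$
over it. Let $y$ and $x_i$ be the first Chern classes of $U^{12}/Y$ and
$l_i$. The cohomology ring of $\pi^{-1}(x)$ is
$\k[y,x_1,x_2,x_3]/(y^k,x_1^k,x_2^k,x_3^k)$, and the Euler class of the
bundle is
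$$
(x_1-y)(x_2-y)\,h(x_1,x_3)\,h(x_2,x_3),\qquad
h(a,b):=\sum_{i+j=k-1}a^ib^j.
$$
The rank of the intersection form is the dimension of the ideal
generated by this class. The annihilator of $h(x_1,x_3)h(x_2,x_3)$ is
generated by $x_1-x_3$ and $x_2-x_3$. So the rank is the dimension of
the ideal generated by $(x_3-y)^2$ in $\k[y,x_3]/(y^k,x_3^k)$. Putting
$t:=x_3-y$, the quotient by this ideal is
$$
\k[y,t]/(t^2,\,y^k,\,ky^{k-1}t).
$$
It has dimension $2k$ if $k=0$ in $\k$, and dimension $2k-1$ otherwise.
Hence the rank is $(k-1)^2$ over $\Q$, but $(k-1)^2-1$ over $\k$.
\end{proof}

\end{document}
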